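\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\G{\Gamma}
\newcommand\R{\mathbb R}
\newcommand\M{\tilde M}
\newcommand\X{\mathcal X}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fp{\mathfrak p}
\newcommand\fl{\mathfrak l}
\newcommand\fc{\mathfrak c}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fa{\mathfrak a}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Superrigidity and a gradient inequality]{Cocycle superrigidity and harmonic maps from a gradient inequality}
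\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the cocycle superrigidity theorem of Fisher and Hitchman for semisimple groups with property $(T)$ and their lattices, and of their existence theorem for harmonic maps into continuum products. No reductivity is assumed.

The main step is a gradient inequality for the energy. It comes from \L ojasiewicz's inequality for one quartic polynomial, and it forces a discrete heat flow to have finite length. This replaces the study of fixed points at infinity, the heat flow in a target of mixed curvature, and the estimates of Matsushima--Murakami and Raghunathan.
\end{abstract}

\maketitle

\section{Introduction}

Zimmer's program seeks to classify the volume preserving actions of a semisimple group $G$, or of a lattice $\G<G$, on compact manifolds. Its basic tool is cocycle superrigidity, which extends Margulis' theorem on linear representations. In higher rank it says that a suitably integrable cocycle is a representation of $G$ up to a compact error \cite{Z,FM}.

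Harmonic maps brought $Sp(1,n)$ and $F_4^{-20}$ into the theory. Corlette \cite{Co2} treated representations of their lattices, and Jost--Yau \cite{JY} and Mok--Siu--Yeung \cite{MSY} found Bochner formulas that also cover higher rank. Corlette--Zimmer \cite{CZ} and Korevaar--Schoen obtained results for cocycles, under hypotheses which keep minimizing sequences from escaping to infinity. Fisher and Hitchman \cite{FH} announced the theorem without such hypotheses. For a recent application see \cite{LM}.

The argument outlined in \cite{FH} starts from an alternative of Korevaar and Schoen: there is a harmonic map or a fixed point at infinity. In the second case the cocycle is moved into a parabolic subgroup. The unipotent radical is then removed by a heat flow in an infinite dimensional manifold of mixed curvature. Convergence of that flow rests on an extension \cite{FH2} of the estimates of Matsushima--Murakami and Raghunathan. A further argument passes from cocompact lattices to $G$. The detailed account is listed as in preparation in \cite{FH2}, and we know of no other proof that covers rank one.

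We avoid all of these steps by showing directly that nothing escapes to infinity. The analysis takes place with a nonpositively curved symmetric target, and the Bochner formula it needs is proved here. Subsections \ref{ss:harm} and \ref{ss:coc} state the results, subsection \ref{ss:method} describes the method and its sources, and Section \ref{s:proofs} contains the proofs.

Throughout, $G$ is a connected semisimple Lie group with finite center, no compact factors and property $(T)$. Thus each simple factor has real rank at least two, or is locally $Sp(1,n)$, $n\ge2$, or $F_4^{-20}$. As in \cite{FM,FH2}, we pass to a finite cover so that every finite dimensional representation of $\fg$ integrates to $G$. Let $\fg=\fk\oplus\fp$ be a Cartan decomposition and $\M=G/K$, with base point $o$.

The group $H<GL(n,\R)$ consists of the real points of an algebraic group. By theorems of Mostow we may assume that $H=L\ltimes U$, where $U$ is unipotent and $L$ is closed under transposition. Then $C=L\cap O(n)$ is maximal compact in $H$, and $\fl=\fc\oplus\fs$, where $\fs$ consists of symmetric matrices. We write $y_0$ for the base point of $H/C$, and $(S,\mu)$ for a standard probability space.

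\subsection{Harmonic map results}\label{ss:harm}

Give $H/C$ any $H$-invariant Riemannian metric. The \emph{continuum product} $X=L^2(S,\mu,H/C)$ consists of the maps $\phi:S\to H/C$ with $d(\phi,y_0)\in L^2$, and carries the $L^2$ distance. Let $\Isom_\mu(X)$ be the group of those isometries of $X$ which have the form $(F\phi)(Ts)=a(s)\phi(s)$, with $T$ a measure preserving automorphism and $a:S\to H$ measurable.

\begin{theorem}\label{t:harm}
Let $\G<G$ be a lattice and $\rho:\G\to\Isom_\mu(X)$ a homomorphism. There is a $\rho$-equivariant harmonic map $f:\M\to X$. If $L/C$ is totally geodesic in $H/C$, then $f$ can be taken totally geodesic, possibly constant.
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item This is \cite[Theorem 1.1]{FH}, where $\G$ is assumed cocompact.
\item By the Koszul formula, $L/C$ is totally geodesic whenever $\fs\perp\fu$ at $y_0$, and in particular when $H$ is reductive. This condition is not stated in \cite[Theorem 1.1]{FH}, but the outline in \cite[\S2.2]{FH} uses it. Example \ref{ex} shows that the last assertion fails for some homogeneous metrics.
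\end{enumerate}

\subsection{Cocycle superrigidity results}\label{ss:coc}

Let $D$ act on $S$ preserving $\mu$. A \emph{cocycle} is a Borel map $\alpha:D\times S\to H$ with $\alpha(gg',s)=\alpha(g,g's)\alpha(g',s)$ almost everywhere. Put $\ell(h)=\log\max(\|h\|,\|h^{-1}\|)$, using the operator norm.

\begin{defn}
A map $h:S\to H$ is $L^2$ if $\ell\circ h\in L^2$. A cocycle $\alpha$ is $L^2$ if each $\alpha(g,\cdot)$ is.
\end{defn}

Since $\alpha(g,s)^{-1}=\alpha(g^{-1},gs)$, this includes all cocycles that are $L^2$ in the sense of \cite{FH}.

\begin{theorem}\label{t:coc}
Let $D$ be $G$ or a lattice in $G$, and let $\alpha:D\times S\to H$ be an $L^2$ cocycle. There are an $L^2$ map $h:S\to H$ and continuous homomorphisms $\pi_s:G\to L$ such that
\[ h(gs)^{-1}\alpha(g,s)h(s)=\pi_s(g)\,c(g,s), \]
where $c$ is a cocycle into $C$ and $c(g,s)$ centralizes $\pi_s(G)$. The map $s\mapsto\pi_s$ is Borel and $D$-invariant and takes finitely many values. In particular it is constant if the action is ergodic.
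\end{theorem}

This contains \cite[Theorems 1.3 and 1.4]{FH}, which are the input for the applications given there. We neither use nor reprove the cohomology vanishing theorem \cite[Theorem 1.8]{FH}.

\subsection{The method}\label{ss:method}

Let $E$ be the energy and $\tau$ the tension field. We prove that
\[ |E(f)-a^2|\le b\,\|\tau(f)\|_2^{\,p},\qquad p>1, \]
whenever $E(f)$ is close to a given number $a^2$. One Bochner formula makes $df$ almost parallel. A second then makes it an almost critical point of a quartic polynomial, whose critical values determine the energy. The exponent $p>1$ comes from the finite dimensional \L ojasiewicz inequality \cite{Lo}, and it makes the steps of the flow summable.

The closest earlier ideas are the zero vanishing theorems (see \cite{IN}), which correspond to $a=0$, and the relative version in \cite[\S2.3]{FH}. The use of gradient inequalities to prove convergence is due to \L ojasiewicz and Simon \cite{Si}, and for the discrete scheme to Attouch and Bolte \cite{AB}. The scheme itself, in $\mathrm{CAT}(0)$ spaces, comes from Jost and Mayer \cite{J,May}. Our families of maps are the foliated maps of Gromov \cite{Gr} and \cite{CZ}. Lemma \ref{l:boch} is a Matsushima formula of the kind used in \cite{JY,MSY}. Lemma \ref{l:reg} adapts an argument of \cite{KS}, and Step 2 of subsection \ref{ss:red} adapts one of \cite{Co1}. The new ingredient is Proposition \ref{p:grad}.

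\section{Proofs}\label{s:proofs}

We first reduce Theorem \ref{t:coc} to a statement about symmetric targets, Theorem \ref{t:main}. That statement is proved in subsections \ref{ss:boch} and \ref{ss:flow}. Subsection \ref{ss:prod} deduces Theorem \ref{t:harm}. Unless we say otherwise, constants implied by $\lesssim$ depend only on $G$ and $H$.

\subsection{Cocycles and families of maps}

Give $\M$ the Killing metric. Let $N=L/C$, with the metric $\tr(A^2)$ on $\fs$. It is a Hadamard manifold of bounded curvature.

Let $G$ act on $S$ and let $\alpha:G\times S\to L$ be an $L^2$ cocycle. By \cite[Theorem B.9]{Z} we may assume that the cocycle identity holds everywhere. We discard invariant null sets freely.

A \emph{family} is a Borel map $f:S\times\M\to N$ with $f_{gs}(gx)=\alpha(g,s)f_s(x)$. It is called smooth, or totally geodesic, if almost every $f_s$ is. A family is determined by the map $s\mapsto f_s(o)$. Let $\X$ be the set of families for which this map lies in $L^2(S,\mu,N)$, modulo null sets. Then $\X$ is the fixed set of $K$ in $L^2(S,\mu,N)$, so it is a complete $\mathrm{CAT}(0)$ space.

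\begin{theorem}\label{t:main}
The space $\X$ contains a totally geodesic family.
\end{theorem}

For a smooth map $f:\M\to N$ put $\theta=df$. In frames adapted to $K$ and $C$, we have $\theta\in\Hom(\fp,\fs)$. For an orthonormal basis $e_i$ of $\fp$ write $\theta_i=\theta(e_i)$, $\theta_{ij}=\nabla_i\theta_j=\theta_{ji}$ and $\tau=\sum\theta_{ii}$. Both spaces have curvature tensor $-[[\cdot,\cdot],\cdot]$, so the Ricci identity reads
\begin{equation}\label{e:ricci}
(\nabla_i\nabla_j-\nabla_j\nabla_i)\theta_k=-[[\theta_i,\theta_j],\theta_k]+\theta([[e_i,e_j],e_k]).
\end{equation}

Call a homomorphism $\pi:G\to L$ \emph{compatible} if $\pi(\fk)\subset\fc$ and $\pi(\fp)\subset\fs$. Then $q_\pi(go)=\pi(g)y_0$ is totally geodesic. An element of $L$ fixes $q_\pi$ exactly when it fixes $y_0$ and $dq_\pi=\pi|_\fp$. So the stabilizer of $q_\pi$ is the centralizer $C_\pi$ of $\pi(G)$ in $C$.

\begin{lemma}\label{l:tg}
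The totally geodesic maps $\M\to N$ form finitely many $L$-orbits, and each orbit contains some $q_\pi$.
\end{lemma}

\begin{proof}
Suppose $\nabla\theta=0$ and $f(o)=y_0$. By \eqref{e:ricci}, $\theta$ preserves triple brackets. If $\sum[X_a,Y_a]=0$ with $X_a,Y_a\in\fp$, then $\omega=\sum[\theta X_a,\theta Y_a]$ commutes with $\theta(\fp)$. Hence $\tr\omega^2=0$ and $\omega=0$. So $\theta$ extends to a compatible homomorphism $\pi$ on $\fg=\fp+[\fp,\fp]$. The maps $f$ and $q_\pi$ have the same $1$-jet at $o$, so they are equal.

Since $H^1(\fg,\fl)=0$, the $L$-orbits in the real algebraic set $\Hom(\fg,\fl)$ are open \cite{NR}. Hence there are finitely many. If $\pi$ and $l\pi l^{-1}$ are both compatible, then $l^Tl$ commutes with $\pi$. By the polar decomposition, the two are conjugate under $C$.
\end{proof}

\subsection{Reduction to symmetric targets}\label{ss:red}

Here we deduce Theorem \ref{t:coc} from Theorem \ref{t:main}.

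\smallskip\noindent\emph{Step 1: $D=G$ and $H=L$.}
Take a totally geodesic $f\in\X$. Choose one $q_\pi$ in each orbit of Lemma \ref{l:tg}, and write $f_s=h(s)q_{\pi_s}$ with $h$ Borel. Since $h(s)y_0=f_s(o)$, the map $h$ is $L^2$. Equivariance says that
\[ h(gs)\,\pi_{gs}(g)\,q_{\pi_{gs}}=\alpha(g,s)\,h(s)\,q_{\pi_s}. \]
So $\pi_{gs}=\pi_s$, and $c(g,s)=\pi_s(g)^{-1}h(gs)^{-1}\alpha(g,s)h(s)$ lies in $C_{\pi_s}$. It is a cocycle because it commutes with $\pi_s$.

\smallskip\noindent\emph{Step 2: $D=G$ and $H$ arbitrary.}
We use induction on $\dim U$. The group $H$ acts affinely on the vector space $V=U/[U,U]$, and the stabilizer of $0$ is $L[U,U]$. So $H$ acts linearly on $V\oplus\R$, fixing the last coordinate $\lambda$. This representation is rational, so it turns $\alpha$ into an $L^2$ cocycle into $GL(V\oplus\R)$. Theorem \ref{t:main} gives a totally geodesic family of inner products $q_s(x)$.

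Consider the invariant, integrable function $\log|\lambda|_{q_s(x)}$. Along a geodesic in $\M$, in a basis that diagonalizes the inner products, it equals $\frac12\log\sum\lambda_i^2e^{a_it}$. So it is convex in $x$. Its mean over $S$ does not depend on $x$, so for almost every $s$ it is affine on all geodesics. This forces the $a_i$ with $\lambda_i\ne0$ to coincide. The line orthogonal to $V=\ker\lambda$ is spanned by $(\lambda_ie^{a_it})_i$, so it does not depend on $x$.

Let $(v(s),1)$ span this line. Then $v(gs)=\alpha(g,s)v(s)$. Also $\log^+|v|\in L^2$, because $|v(s)|\le\|q_s(o)\|\,\|q_s(o)^{-1}\|$. Lift $v$ to $u:S\to U$ by a polynomial section. Then $u$ is $L^2$, and $u(gs)^{-1}\alpha(g,s)u(s)$ is an $L^2$ cocycle into $L[U,U]$. This completes the induction.

\smallskip\noindent\emph{Step 3: $D=\G$.}
As in \cite{FH}, we induce. For a Borel fundamental domain $F\subset G$, write $gx=(g\cdot x)\kappa(g,x)$ with $x,g\cdot x\in F$ and $\kappa(g,x)\in\G$. One can choose $F$ so that the word length of $\kappa(g,\cdot)$ is in $L^2(F)$ for every $g$. This is trivial for cocompact $\G$. For irreducible lattices it is due to Shalom, in \cite[\S2]{Sh1} for higher rank and \cite[\S3]{Sh2} for rank one. (In rank one, the word length at depth $t$ in a cusp is $O(e^t)$, and the volume decays like $e^{-(4n+2)t}$ or $e^{-22t}$.) The property passes to products, commensurable lattices and finite central extensions.

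Let $G$ act on $F\times S$ by $g(x,s)=(g\cdot x,\kappa(g,x)s)$. The cocycle $\alpha(\kappa(g,x),s)$ is $L^2$. Steps 1 and 2 straighten it by a map $h(x,s)$, for all $g$ and on an invariant conull set. Fix $x$ for which $h(x,\cdot)$ is $L^2$, and take $g=x\gamma x^{-1}$. Then $g\cdot x=x$ and $\kappa(g,x)=\gamma$. It follows that $s\mapsto h(x,s)\pi_{(x,s)}(x)$ straightens $\alpha$. \qed

\subsection{Two Bochner formulas and the gradient inequality}\label{ss:boch}

For a $G$-invariant function $\phi$ on $S\times\M$, let $\int\phi$ be its mean over $S\times B$. This does not depend on the ball $B\subset\M$. Let $\|\cdot\|_2$ be the corresponding norm. The energy of a family is $E(f)=\int|df|^2$.

We use the following divergence theorem. Let $Y$ be an invariant vector field on $S\times\M$, smooth along $\M$, with $|Y|$ integrable and $\dv Y$ bounded below by an integrable invariant function. Then $\int\dv Y=0$. Indeed, $\int_SY\,d\mu$ is a $G$-invariant vector field on $\M$, hence zero. Now integrate $\dv Y$ against a test function on $\M$, and then over $S$.

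We regard $\fk$ as a subalgebra of $\mathfrak{so}(\fp)$, with the norm $|A|^2=-\tr A^2$.

\begin{lemma}\label{l:alg}
There is $m<\frac12$ such that $\sum_A\tr(ABAB)\le m|B|^2$ for every symmetric operator $B$ on $\fp$. Here $A$ runs over an orthonormal basis of $\fk$.
\end{lemma}

\begin{proof}
The sum is $\langle TB,B\rangle$, where $T=-\sum A\otimes A$ acts on $\fp\otimes\fp$. Let $\mathrm{cas}(\nu)$ be the Casimir eigenvalue of $\fk$ for the highest weight $\nu$. On a constituent $V_\nu$ of $V_\lambda\otimes V_{\lambda'}$ we have $\mathrm{cas}(\nu)\le\mathrm{cas}(\lambda+\lambda')$, so
\[ 2T=\mathrm{cas}(\nu)-\mathrm{cas}(\lambda)-\mathrm{cas}(\lambda')\le2\langle\lambda,\lambda'\rangle . \]
We may therefore take $m=\max|\lambda|^2$, over the weights $\lambda$ of $\fp\otimes\mathbb C$. An element $Z$ of the maximal torus of $\fk$ has the eigenvalues $\pm i\lambda(Z)$. So $2\lambda(Z)^2\le|Z|^2$, and for $Z\neq0$ equality requires $Z$ to have rank two.

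It remains to show that $\fk$ has no element $Z$ of rank two. Such an element lies in one simple factor, so assume $\fg$ is simple. In real rank one the weights are $\pm\epsilon_0\pm\epsilon_i$ for $1\le i\le n$ with $n\ge2$, or $\frac12(\pm\epsilon_1\pm\dots\pm\epsilon_4)$. Each weight is a linear combination of weights other than itself and its negative, which excludes $Z$.

In higher rank, suppose $Z$ rotates the plane spanned by $e_1,e_2$ and kills its orthogonal complement. Take a maximal abelian $\fa\subset\fp$ containing $e_1$, and put $\fa'=\fa\cap e_1^\perp$. Since $[Z,\fa]\perp\fa$, we have $e_2\perp\fa$. So $Z$, $e_1$ and $e_2$ all centralize $\fa'$. The restricted root system is irreducible, so some root $\beta$ is neither orthogonal nor proportional to $e_1$. Take $A\in\fa'$ with $\beta(A)\ne0$, and take $0\neq Y\in\fp\cap(\fg_\beta+\fg_{-\beta})$. Then $Y$ is orthogonal to the centralizer of $A$, hence to $e_1$ and $e_2$. So $Z$ commutes with $A$, with $Y$, and with $[Y,[Y,A]]$. The last vector is a nonzero multiple of the vector in $\fa$ dual to $\beta$. It is not orthogonal to $e_1$, a contradiction.
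\end{proof}

In the rest of this subsection, $f$ is a smooth family with $E(f)<\infty$ and $\|\tau\|_2<\infty$.

\begin{lemma}\label{l:boch}
We have $\|\nabla\theta\|_2\lesssim\|\tau\|_2$.
\end{lemma}

\begin{proof}
Let $A$ run over an orthonormal basis of $\fk^\perp\subset\mathfrak{so}(\fp)$. The tensor $\sum A\otimes A$ is $K$-invariant, hence parallel. Define
\[ Y_i=\sum_A\sum_{j,k,l}A_{ij}A_{kl}\langle\theta_{jk},\theta_l\rangle,\qquad \omega_A=\sum_{i,j}A_{ij}[\theta_i,\theta_j]. \]
Since $A\perp\fk$, we have $\sum A_{ij}[e_i,e_j]=0$. So \eqref{e:ricci} gives $\sum A_{ij}\nabla_i\theta_{jk}=-\frac12[\omega_A,\theta_k]$, and
\[ \dv Y=\tfrac12\sum_A|\omega_A|^2+\sum_{A,B}\tr(ABAB). \]
Here $B$ runs over the components of $(\theta_{ij})$ in an orthonormal basis of $\fs$. Summing $\tr(ABAB)$ over an orthonormal basis of all of $\mathfrak{so}(\fp)$ gives $\frac12(|B|^2-(\tr B)^2)$. By Lemma \ref{l:alg},
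\begin{equation}\label{e:boch}
\dv Y\ge(\tfrac12-m)|\nabla\theta|^2-\tfrac12|\tau|^2 .
\end{equation}
Also $|Y|\lesssim|\theta||\nabla\theta|$. Testing \eqref{e:boch} against $\eta^2$, with $\eta\in C_c^\infty(\M)$, gives
\[ \int_{\M}\eta^2|\nabla\theta|^2\lesssim\int_{\M}\bigl(\eta^2|\tau|^2+|d\eta|^2|\theta|^2\bigr) \]
for each $s$. Hence $\|\nabla\theta\|_2<\infty$, and we may apply the divergence theorem to \eqref{e:boch}.
\end{proof}

On $W=\Hom(\fp,\fs)$ consider the $K\times C$-invariant polynomial
\[ P(\theta)=\tfrac14\sum_{i,j}|[\theta_i,\theta_j]|^2-\tfrac14|\theta|^2 . \]
Its gradient is $(\grad P)_k=\sum_i[\theta_i,[\theta_i,\theta_k]]-\frac12\theta_k$. Since $\sum_i[e_i,[e_i,e_k]]=\frac12e_k$, contracting \eqref{e:ricci} gives the second Bochner formula, that of Eells and Sampson:
\begin{equation}\label{e:es}
\sum_i\nabla_i(\theta_{ik}-\delta_{ik}\tau)=(\grad P)_k .
\end{equation}
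Euler's identity gives
\begin{equation}\label{e:euler}
|\theta|^2=2\langle\grad P,\theta\rangle-8P .
\end{equation}
A polynomial has finitely many critical values. So, by \eqref{e:euler}, the set $\mathcal R$ of norms of critical points of $P$ is finite. We also need \L ojasiewicz's inequality \cite{Lo}: near each critical point $\theta_0$ one has $|P-P(\theta_0)|\le b|\grad P|^p$ for some $b>0$ and $1<p\le2$.

\begin{prop}\label{p:grad}
For each $a\ge0$ there are $\varepsilon,b>0$ and $1<p\le2$, depending only on $a$, $G$ and $L$, with the following property. If the action on $S$ is ergodic and $|\sqrt{E(f)}-a|\le\varepsilon$, then
\[ |E(f)-a^2|\le b\,\|\tau\|_2^{\,p}. \]
\end{prop}

\begin{proof}
Constants here may depend on $a$. Choose $\varepsilon$ so that every critical point in the shell $\Sigma=\{\theta\in W:||\theta|-a|\le4\varepsilon\}$ has norm $a$. By \eqref{e:euler}, $P=-a^2/8$ at these points. By compactness there is $1<p\le2$ with
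\begin{equation}\label{e:loj}
|P+a^2/8|\lesssim|\grad P|^p\quad\text{on }\Sigma .
\end{equation}
Let $\chi:W\to[0,1]$ be smooth, radial, supported in $\Sigma$, and equal to $1$ where $||\theta|-a|\le2\varepsilon$. Put $\delta=\|\tau\|_2$. Since $|E(f)-a^2|$ is bounded, we may assume $\delta\le1$.

Let $\Psi:W\to W$ be smooth, equivariant and compactly supported. Pair \eqref{e:es} with $\Psi(\theta)$ and integrate by parts. Since $|\nabla\Psi(\theta)|\le\sup|d\Psi|\,|\nabla\theta|$, Lemma \ref{l:boch} gives
\[ \Bigl|\int\langle\grad P,\Psi(\theta)\rangle\Bigr|\lesssim\sup|d\Psi|\;\delta^2 . \]
Taking $\Psi=\chi\theta$ and $\Psi=\chi\grad P$, we get
\[ \Bigl|\int\chi\langle\grad P,\theta\rangle\Bigr|\lesssim\delta^2,\qquad\int\chi|\grad P|^2\lesssim\delta^2 . \]
By \eqref{e:euler}, \eqref{e:loj} and H\"older's inequality,
\begin{equation}\label{e:in}
\Bigl|\int\chi\,(|\theta|^2-a^2)\Bigr|\lesssim\delta^2+\int\chi|\grad P|^p\lesssim\delta^p .
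\end{equation}

For the remaining part we use property $(T)$. Let $\phi(s)=|\theta|(s,o)$. Integrating along a geodesic gives $\|\phi\circ g^{-1}-\phi\|_2\le d(o,go)\|\nabla\theta\|_2$. A Kazhdan pair and ergodicity then give $\|\phi-\int\phi\|_2\lesssim\delta$. Since $\sqrt{E(f)}=\|\phi\|_2$, also $\|\phi-\sqrt{E(f)}\|_2\lesssim\delta$. Where $\chi\ne1$ we have $||\theta|-\sqrt{E(f)}|\ge\varepsilon$, and so $||\theta|^2-a^2|\lesssim(|\theta|-\sqrt{E(f)})^2$. Therefore $\int(1-\chi)\,||\theta|^2-a^2|\lesssim\delta^2$. Add this to \eqref{e:in}.
\end{proof}

\subsection{A discrete heat flow}\label{ss:flow}

Define $E$ on all of $\X$ by using Sobolev maps, with $E(f)=\infty$ unless almost every $f_s$ is in $W^{1,2}_{loc}$. The energy of maps into $N$ is lower semicontinuous in $L^2$, and $|df|$ is convex along geodesic homotopies \cite{KS}. So $E$ is lower semicontinuous on $\X$, by Fatou's lemma, and $\sqrt E$ is convex.

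\begin{lemma}\label{l:start}
There is a smooth family $f_0\in\X$ of finite energy.
\end{lemma}

\begin{proof}
The function $g\mapsto\|d(\alpha(g,\cdot)y_0,y_0)\|_2$ is finite, Borel, symmetric and subadditive, hence locally bounded. Fix $0\le\psi\in C_c^\infty(\M)$ such that the measures $\psi(g^{-1}x)\,dg$ on $G$ have mass one. Let $f'_s(x)$ be the barycenter of $g\mapsto\alpha(g,g^{-1}s)y_0$ for this measure. Then $f'\in\X$, and almost every $f'_s$ is locally bounded.

Let $f_{0,s}(x)$ be the barycenter of $g\mapsto f'_s(go)$ for the same measure. The Hessian of $\frac12d(\cdot,y)^2$ is at least the metric. By the implicit function theorem $f_0$ is smooth, and
\[ |df_{0,s}(x)|\le\int_G|d_x\psi(g^{-1}x)|\;d\bigl(f_{0,s}(x),f'_s(go)\bigr)\,dg . \]
The right side is in $L^2(S)$.
\end{proof}

\begin{lemma}\label{l:reg}
Let $v\in\X$ be smooth and $\lambda\in\{0,1\}$. If $u$ minimizes $E+\lambda d(\cdot,v)^2$ on $\X$, then $u$ is smooth and $\tau(u)=-\lambda\exp_u^{-1}v$.
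\end{lemma}

\begin{proof}
Let $\zeta=1_A(s)\eta(x)Z(u_s(x))$, where $A\subset S$ is Borel, $\eta\in C_c^\infty(\M)$, and $Z$ is a smooth compactly supported vector field on $N$. Integrate the $G$-translates of $\zeta$ against Haar measure. The result $\xi$ is a bounded equivariant field along $u$, and $|\nabla\xi|$ is bounded by a multiple of $1+|du|$. The first variation along $\exp_u(t\xi)$ vanishes. Unfolding the integral over $G$ gives
\[ \int_S\int_{\M}\bigl(\langle du,\nabla\zeta\rangle-\lambda\langle\exp_u^{-1}v,\zeta\rangle\bigr)=0 . \]
Using a countable dense set of pairs $(\eta,Z)$, we see that almost every $u_s$ solves the equation weakly. Fix such an $s$ and drop it from the notation. Constants may now depend on $s$ and on a compact set in $\M$.

The function $r=(1+d(\cdot,y_0)^2)^{1/2}$ is convex, with bounded gradient and Hessian. So, after a cutoff, we may take $Z=\grad r$. This gives, weakly,
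\[ \Delta r(u)\ge-\lambda\,dr(\exp_u^{-1}v)\ge\lambda(r(u)-r(v))\ge-r(v). \]
Hence $u$ is locally bounded.

Let $g\in G$ be at small distance $t$ from the identity. Then $u'=u\circ g$ solves the same equation with $v\circ g$ in place of $v$. After parallel transport from $u'$ to $u$, the two tension fields differ by $O(d(u,u')+t)$. Since $d^2$ is smooth and convex on $N\times N$, the function $w=d(u,u')^2+t^2$ satisfies $\Delta w\ge-bw$ weakly, with $b$ independent of $g$. The mean value inequality bounds $w$ locally by its integral, which is $O(t^2)$ because $u\in W^{1,2}_{loc}$. So $u$ is locally Lipschitz. In coordinates $\Delta u$ is then locally bounded, and linear elliptic theory shows that $u$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A minimizer of $E$ is smooth and harmonic by Lemma \ref{l:reg}, and so totally geodesic by Lemma \ref{l:boch}. We construct one.

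Starting from $f_0$, let $f_{k+1}$ minimize $E+d(\cdot,f_k)^2$. It exists and is unique, because the $\mathrm{CAT}(0)$ inequality makes minimizing sequences Cauchy. Put $d_k=d(f_k,f_{k+1})$. By Lemma \ref{l:reg} each $f_k$ is smooth, and
\begin{equation}\label{e:step}
\|\tau(f_{k+1})\|_2=d_k,\qquad E(f_{k+1})+d_k^2\le E(f_k).
\end{equation}
If $f_k$ converges to $u$, then $E(u)\le E(w)+d(w,u)^2$ for all $w\in\X$. Letting $w$ tend to $u$ along geodesics and using convexity, we see that $u$ minimizes $E$.

\smallskip\noindent\emph{The ergodic case.}
Let $a^2=\lim E(f_k)$ and $b_k=E(f_k)-a^2$, and take $\varepsilon,p$ from Proposition \ref{p:grad}. For $k$ at least some $k_0$,
\begin{equation}\label{e:window}
a\le\sqrt{E(f_k)}\le a+\varepsilon .
\end{equation}
For these $k$, with constants depending on $a$, we have $b_{k+1}\lesssim d_k^p$ and $d_k^2\lesssim d_k^p$. So $t\lesssim d_k^p$ on the interval $[b_{k+1},b_{k+1}+d_k^2]$, which lies in $[b_{k+1},b_k]$. Hence $d_k\lesssim\int_{b_{k+1}}^{b_k}t^{-1/p}\,dt$. Since $p>1$,
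\begin{equation}\label{e:length}
\sum_{k\ge k_0}d_k\lesssim\int_0^{(a+\varepsilon)^2-a^2}t^{-1/p}\,dt<\infty .
\end{equation}
So $f_k$ converges. Note that this bound uses only \eqref{e:step} and \eqref{e:window}, and depends only on $a$, $G$ and $L$.

\smallskip\noindent\emph{The general case.}
Write $E_\nu,d_\nu$ for energy and distance on an ergodic component $\nu$. Families can be cut and pasted along invariant sets. So the inequalities expressing minimality, and \eqref{e:step} in particular, hold on almost every component. Thus $\sum_kd_\nu(f_k,f_{k+1})<\infty$ almost everywhere. Split $S$ into countably many invariant sets on which this sum is bounded. On each of them $f_k$ converges, so $E$ has minimizers. Let $u$ be the one nearest to $f_0$. To paste these together in $\X$, we need a uniform bound on $d_\nu(u,f_0)$.

By \eqref{e:es}, $du$ is a critical point of $P$. So $a_\nu=\sqrt{E_\nu(u)}$ lies in the finite set $\mathcal R$. Choose one $\varepsilon$ for all $a\in\mathcal R$, and put $t_\nu=\varepsilon/(\varepsilon+\sqrt{E_\nu(f_0)})$. Let $z$ be the point at the fraction $t_\nu$ of the geodesic from $u$ to $f_0$. Then $z$ is smooth and $\sqrt{E_\nu(z)}\le a_\nu+\varepsilon$.

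The flow started at $z$ satisfies \eqref{e:window} with $a=a_\nu$ for all $k$. By \eqref{e:length} it converges to a minimizer $u'$ with $d_\nu(z,u')\le R$, where $R$ depends only on $G$ and $L$. Then
\[ d_\nu(u,f_0)\le d_\nu(u',f_0)\le R+(1-t_\nu)\,d_\nu(u,f_0). \]
So $d_\nu(u,f_0)\le R/t_\nu$, which is square integrable in $\nu$.
\end{proof}

This completes the proof of Theorem \ref{t:coc}.

\subsection{Maps into continuum products}\label{ss:prod}

Now $H/C$ carries an arbitrary invariant metric. Put $|h|=d(hy_0,y_0)$. Up to constants this is a word length on $H$, so $\ell(h)\lesssim1+|h|$. Constants may now depend on the metric. A homomorphism $\rho:\G\to\Isom_\mu(X)$ is given by an action on $S$ and a cocycle $\alpha$ with $|\alpha(\gamma,\cdot)|\in L^2$. Thus Theorem \ref{t:coc} applies.

The next lemma is immediate if $|h|\lesssim1+\ell(h)$, as for reductive $H$. The definition of $\Isom_\mu(X)$ in \cite{FH} tacitly assumes this bound, but we do not need it.

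\begin{lemma}\label{l:dist}
For such $\alpha$, the map $h$ in Theorem \ref{t:coc} can be chosen with $|h|\in L^2$.
\end{lemma}

\begin{proof}
Let $\mathfrak r$ be the Lie algebra generated by $[\fs,\fu]$, and $R=\exp\mathfrak r$; compare the exponential radical of \cite{O}. The space $\fu$ is the sum of $[\fs,\fu]$ and the centralizer of $\fs$ in $\fu$. That centralizer and $L$ both normalize $[\fs,\fu]$, so $R$ is normal in $H$.

The space $[\fs,\fu]$ is spanned by vectors $Y$ with $[A,Y]=Y$ for some $A\in\fs$. Conjugating by $\exp(A\log t)$ gives $|\exp(\pm tY)|\lesssim1+\log^+t$. Going down the lower central series of $R$, each $r\in R$ is a product of boundedly many such elements, with $t$ polynomially bounded in $\|r\|$. So $|h|\lesssim1+\ell(h)$ on $LR$. It therefore suffices to conjugate $\alpha$ into $LR$ by a map $u$ with $|u|\in L^2$.

The group $L$ acts on $U/R$ through a compact group, since $\fs$ acts trivially. Let $U_k$ be the preimage in $U$ of the $k$th term of the lower central series of $U/R$. Suppose $\alpha$ takes values in $LU_k$. This group acts by Euclidean isometries on $V=U_k/U_{k+1}$. By Guivarc'h \cite{Gu}, the word length of $v\in V$ in $U/U_{k+1}$ is comparable to $\|v\|^{1/k}$ for large $v$. Hence $\|\alpha(\gamma,\cdot)0\|^{1/k}\in L^2$.

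By Schoenberg's theorem there is a map $\iota$ from $V$ to a Hilbert space $\mathcal H$ with $\|\iota v-\iota w\|=\|v-w\|^{1/k}$, equivariant for an isometric action of $\Isom(V)$. So $\G$ acts isometrically on $L^2(S,\mathcal H)$. By property $(T)$ it fixes a point $\xi$; see \cite{BHV} for both facts. Let $v(s)$ be the circumcenter of the compact set of $w\in V$ minimizing $\|\iota w-\xi(s)\|$. Then $v$ is equivariant, and $\|v(s)\|^{1/k}\le2\|\xi(s)-\iota0\|$. Lifting words, we lift $v$ to $u:S\to U_k$ with $|u|\in L^2$. Conjugating by $u$ moves $\alpha$ into $LU_{k+1}$. Eventually $U_k=R$.
\end{proof}

\begin{lemma}\label{l:point}
For each compatible $\pi$ there is a point $y_\pi\in H/C$, fixed by $\pi(K)C_\pi$, such that $go\mapsto\pi(g)y_\pi$ is harmonic. If $L/C$ is totally geodesic, we may take $y_\pi=y_0$, and the map is totally geodesic.
\end{lemma}

\begin{proof}
All invariant metrics on $L/C$ have the same Levi-Civita connection, which gives the second assertion.

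For the first, let $\xi_i$ be the Killing field of $\pi(e_i)$, and put $e(y)=\sum|\xi_i(y)|^2$. If $\pi(K)$ fixes $y$, the tension of $go\mapsto\pi(g)y$ at $o$ is $\sum\nabla_{\xi_i}\xi_i=-\frac12\grad e$. Since $e$ is invariant under $\pi(K)C_\pi$, it suffices to find a local minimum of $e$ on the fixed set of this group.

Let $H'$ be the centralizer of $C_\pi$ in $H$. Its orbits in $\Hom(\fg,\mathfrak h')$ are open \cite{NR}, hence closed. So the homomorphisms $\pi'=h^{-1}\pi h$ with $h\in H'$ and $\pi'(\fk)\subset\fc$ form a closed set. Write $\pi'(e_i)=c_i+s_i+u_i\in\fc\oplus\fs\oplus\fu$. The quantity $e(hy_0)$ depends only on $\pi'$ and bounds the $s_i$ and $u_i$. It also bounds the $c_i$, because $\tr s_i^2+\tr c_i^2=\tr\pi(e_i)^2$. So it attains a minimum, at some $h$. The orbit $H'y_0$ is open in the fixed set of $C_\pi$, so $y_\pi=hy_0$ is the required point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:harm}]
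Take $h$ and $\pi_s$ from Theorem \ref{t:coc}, with $|h|\in L^2$. The $\pi_s$ constructed there are compatible. Define
\[ f(go)(s)=h(s)\,\pi_s(g)\,y_{\pi_s}. \]
This map is $\rho$-equivariant, because $c(\gamma,s)$ commutes with $\pi_s$ and fixes $y_{\pi_s}$. Up to the isometry $h$ of $X$, it takes values in the finite product of copies of $H/C$ formed by the functions constant on the level sets of $s\mapsto\pi_s$. That product is totally geodesic in $X$, so Lemma \ref{l:point} finishes the proof.
\end{proof}

\begin{example}\label{ex}
Let $G=L=SL(3,\R)$, $V=S^2\R^3\otimes(\R^3)^*$ and $H=G\ltimes V$, so that $H/C=\M\times V$. The $G$-constituents of $V$ have dimensions $15$ and $3$. Its $K$-constituents have dimensions $7,5,3,3$. So $V^K=0$, and there is a nonzero $K$-map $\phi:\fp\to V$. Choose an invariant metric for which $V^\perp$ is the graph of $\phi$. Let $S$ be a point and $\rho$ the inclusion of a cocompact lattice $\G<G$.

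Suppose $f=(f_1,f_2)$ is equivariant and totally geodesic. Pulling back the Killing forms of translations gives a $\G$-equivariant linear map $V\to\fg$, which vanishes by Borel density. So $f$ is horizontal for the Riemannian submersion $H/C\to\M$, and $f_1$ is totally geodesic. Being at bounded distance from the identity, $f_1$ is the identity. Hence $df_2$ is the $G$-invariant form defined by $\phi$. Since $H^1(G,V)=0$, adding a constant makes $f_2$ equivariant under $G$. As $V^K=0$, it is then zero, so $\phi=0$. This is a contradiction.
\end{example}

\end{document}
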